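\documentclass[12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\newcommand{\Def}[1]{\emph{#1}}
\newcommand{\EndRemark}{\hfill$\triangle$}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Lab}{\mathsf{L}}
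\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iso}{\cong}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\Gunob}{\Omega^{\mathrm{unob}}}
\newcommand{\Gform}{\Omega^{\mathrm{form}}}
\newcommand{\Sus}{\Sigma^{\infty}_{+}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mir}{mir}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Sheet}{Sheet}
\DeclareMathOperator{\Fold}{Fold}
\DeclareMathOperator{\CH}{CH}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
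\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On unobstructed Lagrangian cobordism groups of symplectic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the cobordism group of unobstructed immersed Lagrangian branes in a symplectic torus $T^*B/T^*_{\Z}B$ of any dimension is the Grothendieck group of the mirror. The same holds rationally for every Lagrangian torus bundle with a Lagrangian section. Branes have fold singularities over $B$ and local systems of arbitrary rank, and unobstructedness is defined by families of Morse complexes. In this setting, the result answers a question of Biran and Cornea, settled by Haug for $T^2$. It also identifies the cobordism relations between fibers with rational equivalences of zero-cycles. The main tool is an h-principle whose only obstruction lies in algebraic $K$-theory.
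\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a symplectic manifold. Lagrangian cobordism in $X$, which goes back to Arnold \cite{Arnold}, is a flexible relation when all immersions are allowed. Its cobordism group is then a homotopy group of a Thom spectrum. This was shown by Eliashberg \cite{Eliashberg} for exact $X$ and by Rathel-Fournier \cite{RF24} in general.

For unobstructed Lagrangians the relation is rigid. Biran and Cornea \cite{BC} showed that suitable cobordisms give cone decompositions in the derived Fukaya category. They obtained a homomorphism $\Theta$ from the cobordism group to the Grothendieck group of that category, and asked when it is an isomorphism. The answer is positive for $T^2$ by Haug \cite{Haug}, for Liouville surfaces by Bosshard \cite{Bosshard}, and for closed surfaces of higher genus by Rathel-Fournier \cite{RF23}.

Much less is known for closed manifolds of higher dimension. Sheridan and Smith \cite{SS} predicted that the unobstructed (cylindrical) cobordism group of a Lagrangian torus bundle is the Grothendieck group of its mirror, with the fibers accounting for the Chow group of zero-cycles. They proved that certain cobordisms between fibers give rational equivalences. Mu\~niz-Brea \cite{MB} compared a tropical subgroup of the cobordism group with the Grothendieck group for bielliptic surfaces. The main difficulty is to construct unobstructed cobordisms out of algebraic relations. In this paper we give such a construction for torus bundles of any dimension, in the Morse-theoretic model of family Floer theory.

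\subsection{Main result}

Fix a field $k$, and let $\Lambda$ be the Novikov field over $k$, with variable $T$ and real exponents. Let $B$ be a closed connected integral affine manifold of dimension $n$, and let $\Aff$ be its sheaf of affine functions with integral slopes. We put $X = T^*B/d\Aff$ and denote by $Y$ the mirror rigid analytic space over $\Lambda$ \cite{KS}. We say that $B$ is a \Def{torus} if it is the quotient of $\R^n$ by a lattice of translations.

We first describe the branes informally. The definitions are in Section \ref{sub:branes}.

A \Def{formal brane} is a graded Lagrangian immersion $L \to X$ of a closed manifold, whose projection to $B$ has only fold singularities, together with a $k$-local system of finite rank. A \Def{Morse complex} on $L$ is a family of chain complexes over $B$ generated by the sheets of $L$. A monomial $T^a$, with $a \in \Aff$, may occur in the differential from a sheet with primitive $f$ to a sheet with primitive $g$ where the area $a+f-g$ is positive. The two sheets of a fold cancel, and the local complexes are glued by coherent homotopy equivalences which are the identity up to terms of positive area. This is the structure that family Floer theory assigns to a Lagrangian \cite{Fukaya, Abouzaid}. A formal brane with a Morse complex $F$ is an \Def{unobstructed brane}. Forgetting the area conditions gives a perfect complex $\mir F$ on $Y$, the \Def{mirror} of the brane.

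Let $\Gunob(X)$ be the group generated by unobstructed branes, with relations given by unobstructed cobordisms in $X \times T^*\R$. We also identify a brane on a finite cover of $L$ with the brane on $L$ obtained by pushing forward its local system. For trivial covers, this is the additivity in the local system imposed by Haug \cite{Haug}. Taking mirrors defines a homomorphism
\[
\Theta: \Gunob(X) \longrightarrow K_0(Y).
\]

\begin{theorem}
\label{thm:main}
\hfill
\begin{enumerate}[label=(\roman*), font=\normalfont]
\item If $B$ is a torus, then $\Theta$ is an isomorphism. Moreover, every perfect complex on $Y$ is the mirror of a single unobstructed brane.
\item For every $B$, the map $\Theta \otimes \Q$ is an isomorphism.
\end{enumerate}
\end{theorem}

The space $Y$ need not be algebraic. If it is projective, Riemann--Roch gives $\Gunob(X) \otimes \Q \iso \CH^*(Y) \otimes \Q$.

Unobstructed branes form a category, whose morphisms are the morphisms of Morse complexes with $T$ inverted. This is the Morse-theoretic Fukaya category. The mirror functor is fully faithful on it by \eqref{eq:invert} below, so for tori it is an equivalence, and $\Theta$ is the Biran--Cornea map of this category.

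\begin{remark}
\label{rmk:scope}
All of our results concern unobstructedness in the sense above. A Morse complex gives a sheaf quantization of $L$ in the equivariant Tamarkin category (Remark \ref{rmk:sheaf}). It is expected to be equivalent to a bounding cochain in the sense of Akaho and Joyce \cite{AJ}. The analogous comparison with augmentations is known for Legendrian curves and surfaces \cite{HR, RS}. We neither prove nor use this equivalence. It would be needed to restate Theorem \ref{thm:main} in terms of holomorphic disks.

For embedded Lagrangians, the restriction to folds is a homotopical one. For instance, by \'Alvarez-Gavela \cite{AG}, it can be achieved by a Hamiltonian isotopy whenever $TL$ is homotopic to a Lagrangian plane field transverse to the fibers.\EndRemark
\end{remark}

\subsection{An h-principle}

Let $\bK$ be the algebraic $K$-theory spectrum of $k$. Regard $\Aff$ as a local system of discrete groups, with classifying spaces $\mathrm{B}\Aff$, and put
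\[
\bE = \Gamma(B; \Sus \mathrm{B}\Aff), \qquad H = \pi_0(\bE \wedge \bK).
\]
The total space of $\mathrm{B}\Aff$ is the $K(\R,1)$-bundle $E^{\omega} \to X$ of \cite{RF24}. By Atiyah duality, $H$ is the $n$-th homology group of $E^{\omega}$ with coefficients in $\bK$, twisted by $TB$. We shall attach a class $\cyc(L) \in H$ to each formal brane and construct a homomorphism $\trop: K_0(Y) \to H$.

A \Def{saucer} is an exact immersed sphere whose front has two sheets over a ball in $B$, joined along the boundary by a cusp edge. The Whitney sphere is an example.

\begin{theorem}
\label{thm:h}
Let $L$ be a formal brane in $X$ and let $V$ be a perfect complex on $Y$. The following are equivalent.
\begin{enumerate}[label=(\roman*), font=\normalfont]
\item The union of $L$ with some finite collection of saucers has a Morse complex with mirror $V$.
\item $\cyc(L) = \trop(V)$.
\end{enumerate}
\end{theorem}

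\subsection{Computations}

\subsubsection{Fibers}

Suppose that $B$ is a torus. A point $y \in Y(\Lambda)$ corresponds to a fiber $F_y$ of $X \to B$ with a unitary rank one local system over $\Lambda$. The translates of the zero section form a second Lagrangian fibration of $X$, for which the $F_y$ are sections. In the next statement, $\Gunob(X)$ is defined using this second fibration.

\begin{theorem}
\label{thm:fibers}
Suppose that $k$ is algebraically closed of characteristic zero, $B$ is a torus and $Y$ is an abelian variety. Then $\sum n_i [F_{y_i}] = 0$ in $\Gunob(X)$ if and only if $\sum n_i y_i$ is rationally equivalent to zero. Thus the fibers generate a subgroup isomorphic to $\CH_0(Y)$.
\end{theorem}

\subsubsection{Branes of rank one}

Theorem \ref{thm:main} fails if local systems of higher rank are left out.

\begin{proposition}
\label{prop:rank_one}
Suppose that $k$ has characteristic zero, $B$ is orientable and $n \geq 2$. Then some unobstructed brane of rank one has zero mirror and has infinite order modulo cobordisms of rank one.
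\end{proposition}

\subsection{Outline of the proof and organization of the paper}

The proof is organized around the following square, where $\Gform(X)$ is the cobordism group of formal branes:
\[
\begin{tikzcd}
\Gunob(X) \arrow{r}{\Theta} \arrow{d} & K_0(Y) \arrow{d}{\trop} \\
\Gform(X)/\text{covers} \arrow{r}{\cyc} & H.
\end{tikzcd}
\]
Section \ref{sec:prelim} contains the definitions. In Section \ref{sec:K}, we compute the $K$-theory of filtered complexes with zero mirror and show that its $K_0$ is generated by elementary local objects, called lenses. This also constructs $\trop$. In Section \ref{sec:formal}, we show that the bottom map is an isomorphism for tori, and a rational isomorphism in general. In Section \ref{sec:h}, we deform lenses into saucers and obtain Theorem \ref{thm:h} together with a relative version. Theorem \ref{thm:main} is deduced in Section \ref{sec:main}, and the computations are carried out in Section \ref{sec:computations}.

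Several ideas come from earlier work. The relation between families of filtered complexes and algebraic $K$-theory is due to Igusa and Klein, following Waldhausen; see \cite{Igusa}. Proposition \ref{prop:formal} is a form of their description of stable homotopy by graded sets with cancelling pairs. Eliashberg and Gromov \cite{EG} brought such methods to Legendrian topology. The cones $F/h$ below are an algebraic form of Guillermou's doubling \cite{Guillermou}, and the descent argument of Lemma \ref{lem:localization} follows the pattern of \cite{TT, Efimov}. Closely related categories over the Novikov ring appear in \cite{IK} and \cite[\S 3.5]{HKKP}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Algebraic $K$-theory}

We write $K$ for the non-connective $K$-theory of small idempotent complete stable $\infty$-categories. A subcategory is \Def{dense} if every object is a retract of one of its objects. An exact functor $\cE \to \cE''$ with kernel $\cE'$ is a \Def{Karoubi projection} if $\cE/\cE' \to \cE''$ is fully faithful with dense image. We use the following facts.

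\begin{enumerate}[label=(K\arabic*)]
\item $K$ preserves filtered colimits, is additive on semi-orthogonal decompositions, and sends a Karoubi projection and its kernel to a fiber sequence \cite{TT, BGT}.
\item An object belongs to a strictly full dense triangulated subcategory if and only if its class in $K_0$ lies in the subgroup generated by that subcategory \cite{Thomason}. In particular, a Karoubi projection whose kernel has $K_{-1} = 0$ is essentially surjective.
\item The spectrum $\bK$ is connective, and $K(R[t]) \simeq K(R)$ for $R$ regular noetherian. For a torsion-free abelian group $G$, the assembly map $\bK \wedge \mathrm{B}G_+ \to K(k[G])$ is an equivalence. For $G = \Z^d$ this is the fundamental theorem \cite{Quillen}, and the general case follows by colimits.
\item Suppose that a ring map $R \to R'$ sends an ideal $I$ isomorphically onto an ideal, and that $\operatorname{Tor}_i^{\Z \ltimes I}(\Z,\Z) = 0$ for $i>0$. Then the map of relative spectra $K(R,I) \to K(R',I)$ is an equivalence \cite{Suslin, Tamme}.
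\end{enumerate}

\subsection{Sheaves on manifolds}
\label{sub:sheaves}

Our sheaves take values in spaces, spectra or idempotent complete stable $\infty$-categories. On a manifold, equivalences of such sheaves are detected on stalks. The value of a sheaf on a compact set is the colimit of its values on neighborhoods. Conversely, a functor on compact sets comes from a sheaf if it is trivial on $\emptyset$, sends unions to pullbacks, and is the colimit of its values on compact neighborhoods \cite[7.3.4.9]{HTT}. For sheaves of spectra, $\Gamma_c$ preserves colimits.

For a presheaf of spaces $\mathcal{F}$ on smooth manifolds, put
\[
\Sing \mathcal{F}(N) = |\mathcal{F}(N \times \Delta^{\bullet})|,
\]
where $\Delta^m \iso \R^m$ is the extended simplex. The functor $\Sing$ preserves colimits of presheaves and finite products, and turns smooth homotopies into homotopies. The space $\Sing \mathcal{F}(\mathrm{pt})$ is unchanged by sheafifying $\mathcal{F}$.

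\begin{theorem}[\cite{BBP}]
\label{thm:BBP}
If $\mathcal{F}$ is a sheaf on smooth manifolds, then $\Sing \mathcal{F}$ is a homotopy invariant sheaf.
\end{theorem}

\subsection{Filtered complexes}

Let $\cO$ be the direct image of the structure sheaf under $Y \to B$. Its local sections are the series $\sum_{a \in \Aff} c_a T^a$, with $c_a \in k$, whose exponents tend to $+\infty$ locally uniformly.

In what follows, $N$ is a manifold with a submersion to $B$, such as $B$ or $B \times \R$. We pull back $\Aff$ and $\cO$ to $N$ without changing the notation. All constructions are natural for smooth maps over $B$.

Let $\cA$ be the $k$-linear category over $N$ with an object $P(f)$ for each locally defined continuous function $f$, and with sheaves of morphisms
\[
\cA(f,g) = \Big\{ \sum c_a T^a \in \cO \;:\; a + f \geq g \text{ whenever } c_a \neq 0 \Big\}.
\]
Composition is multiplication. The strict inequalities $a+f>g$ define an ideal $\cJ \subset \cA$. We define sheaves of stable $\infty$-categories $\cC$, $\cG$ and $\cD$ by sheafifying
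\[
U \mapsto \Perf \cA(U), \qquad U \mapsto \Perf (\cA/\cJ)(U), \qquad U \mapsto \Perf \cO(U).
\]
Reduction modulo $\cJ$ and the assignment $P(f) \mapsto \cO$ give functors
\[
\gr: \cC \to \cG, \qquad \mir: \cC \to \cD.
\]
We call $\gr F$ the \Def{leading term} of $F$, and we denote the kernel of $\mir$ by $\cT$.

The preimage in $Y$ of a small polytope with rational slopes is a regular affinoid. Perfect complexes on it are perfect modules over its ring of functions. Hence $U \mapsto \Perf(Y|_U)$ is a sheaf with stalks $\Perf \cO_b$, and $\cD(B) = \Perf(Y)$.

An element of $\Aff$ which vanishes at $x \in N$ and is non-negative near $x$ is zero. So $\cA_x(f,f) = k \oplus \cJ_x(f,f)$. This ring is local because geometric series converge. Therefore finite sums of the $P(f)$ form a Krull--Schmidt category, and the stalk $\cC_x$ consists of bounded complexes of such sums. The same holds for $\cG_x$. An object of $\cC(N)$ is thus a collection of local complexes glued by coherent homotopy equivalences.

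For a continuous function $h$, the rule $P(f) \mapsto P(f+h)$ defines an automorphism $F \mapsto F(h)$ of $\cC$ and of $\cG$. If $h \geq 0$, the monomial $1$ gives a natural map
\[
\tau_h: F(h) \to F,
\]
whose cone we denote by $F/h$. The map $\mir \tau_h$ is the identity, while $\gr \tau_h = 0$ where $h>0$. For $Z \subset N$ compact and $F,G \in \cC(Z)$, we have
\begin{equation}
\label{eq:invert}
\Hom_{\cD(Z)}(\mir F, \mir G) = \colim_{c \to +\infty} \Hom_{\cC(Z)}(F(c), G).
\end{equation}
Indeed, this can be checked on stalks and on the generators $P(f)$, where it is clear.

\begin{definition}
For continuous functions $f \geq g$, let $W(f,g)$ be the cone of $1: P(f) \to P(g)$. It is a \Def{lens in} an open set $U \subset N$ if $f=g$ outside a compact subset of the interior of a closed ball in $U$. Lenses lie in $\cT$. We use the same name and notation for their leading terms.
\end{definition}

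\subsection{Branes and cobordisms}
\label{sub:branes}

Let $\Lab$ be a groupoid of labels. Unless stated otherwise, it is the groupoid $\Vect$ of finite-dimensional $k$-vector spaces. A \Def{sheet} over $N$ is a triple $(f,E,d)$, where $f$ is a section of $C^{\infty}/\Aff$, $E$ is a local system of labels, and $d$ is a locally constant integer. A \Def{fold} is a quadruple $(f,u,E,d)$, where in addition $u$ is a smooth function. Sheets and folds form sheaves of groupoids $\Sheet$ and $\Fold$. Let $\Fold^{\times} \subset \Fold$ be the subsheaf on which $u$ is nowhere zero.

We consider finite sums of sheets and folds, subject to the identification
\begin{equation}
\label{eq:fold}
(f,u,E,d) =
\begin{cases}
(f+u^{3/2},E,d+1) + (f-u^{3/2},E,d) & \text{where } u>0,\\
\emptyset & \text{where } u<0.
\end{cases}
\end{equation}
Precisely, let $\cW = \cW^{\Lab}$ be the pushout, in sheaves of $E_\infty$-monoids, of the diagram
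\[
\Free(\Sheet) \longleftarrow \Free(\Fold^{\times}) \longrightarrow \Free(\Fold),
\]
where the left map is \eqref{eq:fold}. The stalk $\cW_x$ is the free symmetric monoidal groupoid on the germs of sheets and the germs of folds with $u(x)=0$.

\begin{definition}
A \Def{formal brane} over $N$ is a section of $\cW$ such that $du \neq 0$ at the zeros of each function $u$. A \Def{saucer} is a formal brane consisting of one fold $(f,u,k,d)$ for which $\{u \geq 0\}$ is a closed ball.
\end{definition}

A sheet describes the graph of $df$, and a fold describes the Lagrangian
\[
\{ (x, df + \tfrac32 v \, du) : v^2 = u(x) \}.
\]
The second expression is the general form of a Lagrangian near a fold singularity. So a formal brane over $B$ is a Lagrangian immersion in $X$ with only folds, with a local system and a Maslov potential $d$. The germs of $f$ and $u$ across the fold locus are kept as part of the data, like a collar. Formal branes over $B \times \R$ are Lagrangians in $X \times T^*\R$.

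Put $u_+ = \max(u,0)$. The leading term $\gr L \in \cG(N)$ of a section $L$ of $\cW$ is defined additively by
\[
\gr(f,E,d) = E \otimes P(f)[d], \qquad \gr(f,u,E,d) = E \otimes W(f+u_+^{3/2}, f-u_+^{3/2})[d].
\]
Different local representatives of $f$ are identified by the isomorphisms $T^a: P(f) \to P(f+a)$. The definition respects \eqref{eq:fold}, since the differential of the second complex is zero in $\cG$ where $u>0$ and is the identity where $u<0$.

\begin{definition}
A \Def{Morse complex} on a formal brane $L$ over $N$ is an object $F \in \cC(N)$ with an isomorphism $\gr L \iso \gr F$. The pair $(L,F)$ is an \Def{unobstructed brane}.
\end{definition}

For smooth $h$, we write $L(h)$ for the result of adding $h$ to every $f$. Let $s$ be the coordinate on $\R$.

\begin{definition}
An \Def{unobstructed cobordism} is an unobstructed brane $(L,F)$ over $B \times \R$ which has the following form for $s \gg 0$, and likewise for $s \ll 0$. There are unobstructed branes $(L_j,F_j)$ over $B$, called the \Def{ends}, and distinct numbers $c_j$, such that $L = \bigsqcup_j L_j(c_j s)$. Moreover, $F$ is an iterated extension of the $F_j(c_j s)$, compatibly with the identifications of leading terms.
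\end{definition}

Suppose that $\widetilde{L}$ is obtained by pulling back the geometric data of $L$ along a finite covering, possibly of degree zero on some components. Suppose also that the local system of $L$ is the direct image of that of $\widetilde{L}$. We then call $\widetilde{L}$ a \Def{cover} of $L$. In this case $\gr \widetilde{L} = \gr L$, so the two have the same Morse complexes.

\begin{definition}
The group $\Gunob(X)$ is generated by the unobstructed branes over $B$, with two kinds of relations. For each unobstructed cobordism, the sum of the positive ends equals the sum of the negative ends. For each cover, $[\widetilde{L},F] = [L,F]$.
\end{definition}

\begin{lemma}
\label{lem:theta}
The formula $\Theta[L,F] = [\mir F]$ defines a homomorphism to $K_0(Y)$.
\end{lemma}
\begin{proof}
Restricting $\cD$ from $N \times \R$ to a slice $N \times \{s\}$ is an equivalence on stalks. So an object of $\cD$ is pulled back from $N$ near each compact subset of a slice. For a cobordism, it follows that the isomorphism class of $\mir F|_{B \times \{s\}}$ is independent of $s$. For $\pm s \gg 0$, its class in $K_0(Y)$ is the sum of the classes of the corresponding ends. The relation for covers does not change $F$.
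\end{proof}

\section{The $K$-theory of filtered complexes}
\label{sec:K}

In this section, $A \subset Z$ are compact subsets of $N$. For a sheaf of categories $\cE$, we write $\cE(Z,A)$ for the kernel of $\cE(Z) \to \cE(A)$. We write $\cK\cE$ for the sheaf of spectra associated to $U \mapsto K(\cE(U))$.

\subsection{Localization}

\begin{lemma}
\label{lem:localization}
Let $\cE$ be $\cT$ or $\cG$.
\begin{enumerate}[label=(\roman*), font=\normalfont]
\item Let $F,G \in \cE(Z)$, or let $F \in \cT(Z)$ and $G \in \cC(Z)$. Then
\[
\Hom(F|_A,G|_A) = \colim_h \Hom(F(h),G),
\]
where $h \geq 0$ ranges over the smooth functions with compact support in $N \setminus A$.
\item The lenses in $N \setminus A$ generate a dense triangulated subcategory of $\cE(Z,A)$.
\item The functor $\cE(Z) \to \cE(A)$ is a Karoubi projection, and
\[
K(\cE(Z,A)) \simeq \Gamma_c(Z \setminus A; \cK\cE).
\]
\end{enumerate}
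\end{lemma}
\begin{proof}
(i) Consider the colimit over $h$ of the sheaves of morphisms from $F(h)$ to $G$. At a point $x \in A$, its stalk is $\Hom(F_x,G_x)$. At any other point the stalk is zero. For $\cG$ this is because $\gr \tau_1=0$. In the other cases it follows from \eqref{eq:invert}, since $\mir F = 0$. Now take sections over $Z$.

(ii) Let $F \in \cE(Z,A)$. For the same reasons, $\tau_c: F(c) \to F$ vanishes for some constant $c>0$. Choose $h$ as in (i), with $h \leq c$ and with $h=c$ near the support of $F$. Then $F(c) \to F(h)$ is an isomorphism on stalks. Thus $\tau_h=0$, and $F$ is a retract of $F/h$.

Near $Z$, write $h = h_1 + \dots + h_r$, where $h_i \geq 0$ is supported in the interior of a ball $D_i \subset N \setminus A$. We take the balls so small that $F$ is a finite complex of objects $P(f)$ near $D_i$. By the octahedral axiom, $F/h$ is an iterated extension of the objects $F(h_1+\dots+h_{i-1})/h_i$. The $i$-th of these is supported in the interior of $D_i$. It is an iterated extension of shifts of lenses $W(f+h_i,f)$.

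(iii) The cones $F/h$ in (i) lie in $\cE(Z,A)$. Hence (i) shows that $\cE(Z)/\cE(Z,A) \to \cE(A)$ is fully faithful. The image contains all lenses, so it is dense by (ii) for the pair $(A,\emptyset)$.

For compact sets $Z_1$ and $Z_2$, the Karoubi projections $\cE(Z_1 \cup Z_2) \to \cE(Z_2)$ and $\cE(Z_1) \to \cE(Z_1 \cap Z_2)$ have the same kernel. By (K1), the functor $Z \mapsto K(\cE(Z))$ therefore satisfies the conditions of Section \ref{sub:sheaves}. So $K(\cE(Z)) = \Gamma(Z;\cK\cE)$. The relative statement follows by taking fibers.
\end{proof}

\subsection{The local computation}

Let $\cH$ be the locally constant sheaf of spectra $\bK \wedge \mathrm{B}\Aff_+$. Since $B$ is a finite complex, $\Gamma(B;\cH) = \bE \wedge \bK$. The group $\Aff$ acts freely on the sheaf $C^0$ of continuous functions, so there is a classifying map $C^0/\Aff \to \mathrm{B}\Aff$.

\begin{lemma}
\label{lem:local}
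There is a natural fiber sequence
\[
\cK\cT \xrightarrow{\ \gr\ } \cK\cG \xrightarrow{\ \cyc\ } \cH.
\]
The objects $P(f)$ give an equivalence $\bK \wedge (C^0/\Aff)_+ \simeq \cK\cG$, under which $\cyc$ is induced by the classifying map.
\end{lemma}
\begin{proof}
Replacing $\cO$ by the group algebra $k[\Aff]$ gives polynomial versions $\cA^{\pol}$, $\cC^{\pol}$, $\cD^{\pol}$ and $\cT^{\pol}$. It does not change $\cG$. Formula \eqref{eq:invert} and Lemma \ref{lem:localization} hold for these versions, with the same proofs. Fix $x \in N$.

\emph{Step 1: the functor $\cT^{\pol}_x \to \cT_x$ is an equivalence.}
Both sides are generated by lenses. The complex $\Hom(W(f,g),P(e))$ is a shift of $\cA_x(f,e)/\cA_x(g,e)$. In a convergent series, all but finitely many exponents satisfy $a+g \geq e$ near $x$. So this quotient is the same in both versions.

\emph{Step 2: the map $K(\cC^{\pol}_x) \to K(\cG_x)$ is an equivalence.}
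By (K1), it suffices to consider finitely many objects $P(f_1), \dots, P(f_r)$. Since $\Aff$ contains the constants, we may assume that $f_i(x)=0$. Let $R$ be the endomorphism ring of their sum in $\cA^{\pol}_x$. Let $R'$ be spanned by the $T^a$ with $a(x) \geq 0$, and let $\mathfrak{m} \subset R'$ be spanned by those with $a(x)>0$. Then $R$ is a subring of the matrix ring $M_r(R')$. The ideal of $R$ defined by $\cJ$ is $I = M_r(\mathfrak{m})$, and it is also an ideal of $M_r(R')$.

As a module over $\Z \ltimes I$, the ideal $I$ is the colimit of a sequence of free modules of rank one. The $j$-th generator maps to $T^{2^{-j}}$, and the $j$-th transition map is multiplication by $T^{2^{-j-1}}$. Thus $I$ is flat. Since also $I=I^2$, the hypothesis of (K4) holds, and
\[
K(R,I) \simeq K(M_r(R'),I) \simeq K(R',\mathfrak{m}).
\]
Now $R' \iso k[\Z^n][\R_{\geq 0}]$ and $R'/\mathfrak{m} = k[\Z^n]$. The monoid $\R_{\geq 0}$ is a filtered union of finitely generated free commutative monoids \cite[\S 6.1]{GR}. By (K3), $K(R',\mathfrak{m})=0$.

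\emph{Step 3: the computation of $K(\cG_x)$.}
Suppose that there are non-zero morphisms in both directions between $P(f)$ and $P(g)$ in $(\cA/\cJ)_x$. Then there are $a$ and $a'$ such that $a+f-g$ and $a'+g-f$ are non-negative near $x$ and vanish at $x$. Their sum $a+a'$ is then zero, so $g = f+a$ near $x$. The existence of a non-zero morphism is therefore a partial order on $C^0_x/\Aff_x$. Also, each $P(f)$ has endomorphism ring $k$. By (K1), $K(\cG_x)$ is a sum of copies of $\bK$ indexed by $C^0_x/\Aff_x$.

\emph{Step 4: conclusion.}
The assembly maps give a commutative square
\begin{equation}
\label{eq:assembly}
\begin{tikzcd}
\bK \wedge (C^0/\Aff)_+ \arrow{r} \arrow{d} & \cK\cC^{\pol} \arrow{d}{\mir} \\
\bK \wedge \mathrm{B}\Aff_+ \arrow{r} & \cK\cD^{\pol}.
\end{tikzcd}
\end{equation}
The top map is an equivalence by Steps 2 and 3, and the bottom map by (K3). By \eqref{eq:invert}, $\cC^{\pol}_x \to \cD^{\pol}_x$ is a Karoubi projection. So the fiber of the right map is $\cK\cT^{\pol} \simeq \cK\cT$. We define $\cyc$ to be the composite $\cK\cG \simeq \cK\cC^{\pol} \to \cK\cD^{\pol} \simeq \cH$.
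\end{proof}

Each $C \in \cG(Z,A)$ now has a class $\cyc(C) \in \pi_0 \Gamma_c(Z \setminus A;\cH)$. For a formal brane, we put $\cyc(L) = \cyc(\gr L)$.

\subsection{Generation by lenses}

\begin{proposition}
\label{prop:lenses}
\hfill
\begin{enumerate}[label=(\roman*), font=\normalfont]
\item The spectrum $K(\cT(Z,A))$ is connective, and $K_0(\cT(Z,A))$ is generated by the lenses in $N \setminus A$.
\item If $C \in \cG(Z,A)$ and $\cyc(C)=0$, then $C$ is an iterated extension of shifts of lenses in $N \setminus A$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Put $S = Z \setminus A$, and let $\cN$ be the fiber of $\bK \wedge C^0_+ \to \bK$. Its homotopy sheaves are $K_i(k) \otimes \cS$, where $\cS$ is the kernel of the augmentation of the free abelian sheaf $\Z[C^0]$.

A continuous function $\rho$ acts on $\cS$ by $m_{\rho}[f] = [\rho f]$. This endomorphism is the identity on open sets where $\rho=1$, and is zero on open sets where $\rho=0$. Sections of $K_i(k) \otimes \cS$ can therefore be cut off, so these sheaves are soft. Hence $\Gamma_c(S;\cN)$ is connective, with $\pi_0 = \Gamma_c(S;\cS)$. The same holds on open subsets of $S$.

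Lemma \ref{lem:local} gives a map $\cN \to \cK\cT$. Over an open set $U \subset S$ on which $\Aff$ is constant, this map identifies $\cK\cT$ with the homotopy orbits $\cN_{h\Aff}$. Thus
\[
\Gamma_c(U;\cK\cT) = \Gamma_c(U;\cN)_{h\Aff}.
\]
The spectrum $\Gamma_c(S;\cK\cT)$ is the colimit of these spectra over all such $U$. So it is connective, and by Lemma \ref{lem:localization}(iii) we obtain a surjection
\begin{equation}
\label{eq:onto}
\Gamma_c(S;\cS) \longrightarrow K_0(\cT(Z,A)).
\end{equation}

For a lens $W(f,g)$, this map sends $[g]-[f]$ to the class of the lens. To see this, repeat the polynomial construction with $\Aff$ replaced by the zero group. The objects $P(f)$ are then partially ordered at each point, so the horizontal maps of \eqref{eq:assembly} are again equivalences. The sheaf $\cK\cT^{\pol}$ becomes $\cN$, and $\cN \to \cK\cT$ is induced by the inclusion $0 \subset \Aff$. The lens is already defined in this smaller category. Its class in $\Gamma_c(S;\cS)$ can be read off on stalks, where it is $[g]-[f]$.

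It remains to show that these sections generate $\Gamma_c(S;\cS)$. Let $\xi$ be a section. Choose functions $\chi_1, \dots, \chi_r$, supported in small balls in $N \setminus A$, with sum $1$ near the support of $\xi$. Put $\rho_j = \chi_1+\dots+\chi_j$. Since $m_0 \xi = 0$, we have
\[
\xi = \sum_j (m_{\rho_j} - m_{\rho_{j-1}}) \xi.
\]
On the $j$-th ball, $\xi$ is a finite combination of symbols $[f]$. So the $j$-th term is a combination of sections $[g]-[g']$, where $g=g'$ outside the support of $\chi_j$. Comparing both functions with $\min(g,g')$ writes this as a difference of two sections associated to lenses.

(ii) By Lemmas \ref{lem:localization}(iii) and \ref{lem:local}, the class of $C$ comes from $K_0(\cT(Z,A))$. By (i), it is a combination of classes of lenses. Now apply Lemma \ref{lem:localization}(ii) and (K2).
\end{proof}

\subsection{Filtered models of perfect complexes}

\begin{proposition}
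\label{prop:lift}
Let $V \in \cD(Z)$, and let $F_A \in \cC(A)$ be given with an isomorphism $\mir F_A \iso V|_A$. Then these data extend to an object $F \in \cC(Z)$ with $\mir F \iso V$.
\end{proposition}
\begin{proof}
Suppose first that $V = \mir G$ for some $G \in \cC(Z)$. By \eqref{eq:invert}, after replacing $G$ by some $G(c)$, the given isomorphism comes from a map $G|_A \to F_A$. Hence $F_A$ is the cone of a map $C_A \to G|_A$ with $C_A \in \cT(A)$. By Lemma \ref{lem:localization}(iii), Proposition \ref{prop:lenses}(i) and (K2), the object $C_A$ extends to some $C \in \cT(Z)$. By Lemma \ref{lem:localization}(i), the map extends to a map $C(h) \to G$. Its cone is the required $F$.

For general $V$, note that $\cC_x \to \cD_x$ is a Karoubi projection and that $K_{-1}(\cT_x)=0$. By (K2), $V$ lifts to $\cC$ near every point. Cover $Z$ by compact sets $Z_1, \dots, Z_r$ on which it lifts. Apply the first case in turn to the pairs
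\[
\big(Z_i, \ Z_i \cap (A \cup Z_1 \cup \dots \cup Z_{i-1})\big),
\]
and glue the results.
\end{proof}

For $V \in \Perf(Y)$, choose $F \in \cC(B)$ with $\mir F \iso V$ and define
\[
\trop(V) = \cyc(\gr F) \in H.
\]
By \eqref{eq:invert}, two choices $F$ and $F'$ are related by maps $F \leftarrow F(c) \to F'$ with cones in $\cT(B)$. So $\trop(V)$ is well defined by Lemma \ref{lem:local}. Morphisms also lift by \eqref{eq:invert}, so $\trop$ is additive on exact triangles. It therefore defines a homomorphism $K_0(Y) \to H$.

\section{Cobordism groups of formal branes}
\label{sec:formal}

Two formal branes over $B$ are \Def{formally cobordant} if there is a formal brane over $B \times \R$ which is the pullback of the first for $s \ll 0$ and of the second for $s \gg 0$. We denote the monoid of cobordism classes by $\Gform(X;\Lab)$, and omit $\Lab$ when it is $\Vect$.

\subsection{Reduction to stable homotopy theory}

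Let $\kappa: \Sus \Vect \to \bK$ be adjoint to the group completion map $\Vect \to \Omega^{\infty}\bK$.

\begin{proposition}
\label{prop:formal}
\hfill
\begin{enumerate}[label=(\roman*), font=\normalfont]
\item The restriction of $\Sing \cW^{\Lab}$ to the open subsets of $B$ is the locally constant sheaf $\Omega^{\infty}\Sus(\mathrm{B}\Aff \times \Lab)$. As a sheaf of grouplike $E_\infty$-monoids, it is freely generated by the sheets of degree zero.
\item We have $\Gform(X;\Lab) \iso \pi_0(\bE \wedge \Lab_+)$. Every element of $\pi_1(\bE \wedge \Lab_+)$ is represented by a formal brane over $B \times \R$ supported in $B \times (0,1)$.
\item For $\Lab=\Vect$, the map $\cyc$ is induced by $\kappa$ on both groups.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Define $\cW'$ in the same way as $\cW$, but replace each $f \in C^{\infty}/\Aff$ by its $\Aff$-torsor of representatives. There is a forgetful map $\cW \to \cW'$.

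Consider the lifts to $\cW$ of a given section of $\cW'$ over $N$. They form a sheaf of sets which is locally non-empty. One can take affine combinations of lifts with smooth coefficients, because \eqref{eq:fold} is affine in $f$. A partition of unity gives a global lift, and linear interpolation retracts $\cW \times_{\cW'} N$ onto it. As a presheaf, $\cW$ is the colimit of these fiber products. Hence $\Sing \cW \simeq \Sing \cW'$. The same argument identifies $\Sing$ of the sheaf of degree zero sheets with $\mathrm{B}\Aff \times \Lab$.

Let $\cW'_0$ be the version of $\cW'$ with the constant group $\Aff_b$ in place of $\Aff$. It is a sheaf on all manifolds, with an action of $\pi = \pi_1(B,b)$. The space $\cW'(N)$ is the fiber of
\[
(\cW'_0)_{h\pi}(N) \to \mathrm{B}\pi(N)
\]
over the pullback of the universal cover of $B$. The sheaf $\mathrm{B}\pi$ is homotopy invariant, so taking this fiber commutes with $\Sing$. By Theorem \ref{thm:BBP}, $\Sing \cW'$ is a locally constant sheaf on $B$, with stalk $\Sing \cW'_0(\mathrm{pt})$.

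To compute the stalk, put $G = \mathrm{B}\Aff_b \times \Lab$. The function $u$ takes values in $\R$ for $\Fold$, and in $\R \setminus \{0\}$ for $\Fold^{\times}$. So the stalk is the pushout of $E_\infty$-monoids
\[
\Free(G \times \Z) \longleftarrow \Free(G \times \Z \times \{\pm\}) \longrightarrow \Free(G \times \Z).
\]
Equivalently, it is obtained from $\Free(G \times \Z)$ by attaching a path from $(g,d)+(g,d+1)$ to $0$, naturally in $g \in G$, for each $d$. This monoid is grouplike. Its spectrum is the smash product of $\Sus G$ with the cofiber of the map
\[
\bigoplus_{\Z} \Sph \to \bigoplus_{\Z} \Sph, \qquad e_d \mapsto e_d + e_{d+1}.
\]
That cofiber is $\Sph$, generated by $e_0$. This proves (i).

(ii) By (i), $\pi_j \Sing \cW(B) = \pi_j(\bE \wedge \Lab_+)$ for $j \geq 0$. Vertices of $\Sing \cW(B)$ are sections of $\cW$ over $B$. Paths between them are represented by edge paths. After reparametrizing and concatenating the edges, we obtain sections over $B \times \R$ which are constant outside a compact subset of $B \times (0,1)$.

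It remains to arrange that $du \neq 0$ on $\{u=0\}$. The germs of folds of a section assemble into a single function $u$ on a manifold \'etale over the base. Replace $u$ by $u+\eps\chi$, where $\chi$ is a cutoff function equal to $1$ near the zeros of $u$. By Sard's theorem, this gives a formal brane for almost all small $\eps$, and varying $\eps$ gives a homotopy. If the ends are already formal branes, we may also cut off $\chi$ along the ends.

(iii) The map $\cyc \circ \gr: \cW \to \Omega^{\infty}\cH$ is a natural map of $E_\infty$-monoids, and $\cH$ is homotopy invariant. It therefore factors through $\Sing \cW$. By (i), it is determined by its restriction to the sheets of degree zero. By Lemma \ref{lem:local}, this restriction is adjoint to $\mathrm{id} \wedge \kappa$.
\end{proof}

In particular, $\Gform(X)$ is a group. A saucer represents zero in it, since $u$ can be lowered until it is everywhere negative.

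\subsection{The relation for covers}

Let $\Cov = \Free(\Vect)$ be the groupoid of finite families of vector spaces. A formal brane with labels in $\Cov$ is the same as a formal brane $L$ together with a cover $\widetilde{L}$.

The group completion of $\Cov$ is $\Omega^{\infty}\Sus\Vect$. Let
\[
t, \sigma: \Sus \Cov \to \Sus \Vect
\]
be, respectively, the adjoint of the group completion map and the map induced by direct sum. We have $\kappa t \simeq \kappa \sigma$. Passing to $\widetilde{L}$ and passing to $L$ are maps of $E_\infty$-monoids $\cW^{\Cov} \to \cW^{\Vect}$. By restricting them to sheets of degree zero and using Proposition \ref{prop:formal}(i), we see that they induce $t$ and $\sigma$.

\begin{proposition}
\label{prop:exact}
If $B$ is a torus, then for every $j$ the sequence
\begin{equation}
\label{eq:exact}
\pi_j(\bE \wedge \Cov_+) \xrightarrow{\ t-\sigma\ } \pi_j(\bE \wedge \Vect_+) \xrightarrow{\ \kappa\ } \pi_j(\bE \wedge \bK) \longrightarrow 0
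\end{equation}
is exact. For general $B$, it is exact after tensoring with $\Q$.
\end{proposition}
\begin{proof}
\emph{Step 1.} We first prove exactness with $\pi_j(\bE \wedge -)$ replaced by $[\Sigma^{\infty}Q,-]$, where $Q$ is a finite pointed complex.

For an $E_\infty$-monoid $M$, the ring spectrum $\Sus M^{\mathrm{gp}}$ is obtained from $\Sus M$ by inverting $\pi_0 M$, since the two have the same universal property. Hence
\begin{equation}
\label{eq:completion}
[\Sigma^{\infty}Q, \Sus M^{\mathrm{gp}}] = [\Sigma^{\infty}Q, \Sus M][(\pi_0 M)^{-1}].
\end{equation}
For a map $x: \Sigma^{\infty}Q \to \mathbf{F}$ of spectra, let $x^{\sharp}$ be the composite
\[
\Sigma^{\infty}Q \to \Sus Q \to \Sus \Omega^{\infty}\mathbf{F}.
\]
Here the first map is the inclusion of the fiber of the augmentation, and the second is induced by the adjoint of $x$. Note that $0^{\sharp}=0$. The counit $\Sus\Omega^{\infty}\mathbf{F} \to \mathbf{F}$ sends $c \cdot x^{\sharp}$ to $x$ for every $c \in \pi_0\mathbf{F}$, because the first map kills constants.

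Let $x \in [\Sigma^{\infty}Q,\bK]$. By \eqref{eq:completion} for $M=\Vect$, some $c \cdot x^{\sharp}$ lifts to $\Sus\Vect$. The map $\kappa$ sends this lift to $x$. So $\kappa$ is surjective.

Now let $x \in [\Sigma^{\infty}Q,\Sus\Vect]$ satisfy $\kappa x=0$. By \eqref{eq:completion} for $M=\Cov$, some $c \cdot x^{\sharp}$ lifts to an element $y \in [\Sigma^{\infty}Q,\Sus\Cov]$. Then $t(c'y)=x$ for every $c' \in \pi_0\Cov$. The image of $\sigma y$ in $\Sus\Omega^{\infty}\bK$ is a translate of $(\kappa x)^{\sharp}=0$. So $\sigma y$ is killed by an element of $\pi_0\Vect$, which we lift to $c' \in \pi_0\Cov$. Then $x=(t-\sigma)(c'y)$.

\emph{Step 2.} Call a spectrum \Def{good} if \eqref{eq:exact} is exact for all $j$ with that spectrum in place of $\bE$. Good spectra are closed under shifts, sums and filtered colimits. By Step 1, $\Sph$ is good. Hence all rational spectra are good, which proves the second assertion.

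The Moore spectrum $\Sph/m$ is also good. For $j \geq 2$, duality gives $\pi_j(\Sph/m \wedge -) = [\Sigma^{\infty}Q,-]$ for a Moore space $Q$, and Step 1 applies. For $j \leq 1$, the three groups are the reductions modulo $m$ of the groups for $\Sph$. This is because $\Sus\Cov$, $\Sus\Vect$ and $\bK$ are connective with torsion-free $\pi_0$. Reduction modulo $m$ is right exact.

\emph{Step 3.} Suppose that $B$ is a torus. Then $\Aff/\R$ is the constant sheaf $\Z^n$, and we have a map
\[
\bE \to \Gamma(B;\Sus \mathrm{B}\Z^n).
\]
Tori split stably, so the target is a finite sum of spheres. The reduced integral homology of the discrete group $\R$ is rational, so the cofiber $\mathbf{V}$ is a rational spectrum.

The map from the sum of spheres to $\mathbf{V}$ is determined by homomorphisms $\Z^{r_d} \to \pi_d\mathbf{V}$. Choose a basis of each $\Z^{r_d}$ whose non-zero images are linearly independent. This exhibits $\bE$ as a sum of spheres, a rational spectrum, and shifts of the fiber of $\Sph \to \Sph_{\Q}$. That fiber is $\colim_m \Sigma^{-1}\Sph/m$. So $\bE$ is good.
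\end{proof}

Propositions \ref{prop:formal} and \ref{prop:exact} give the following statement, in which we identify $\pi_0\Gamma_c(B \times (0,1);\cH)$ with $\pi_1(\bE \wedge \bK)$.

\begin{corollary}
\label{cor:formal}
Each of the following holds for some integer $m \geq 1$, which can be taken to be $1$ if $B$ is a torus.
\begin{enumerate}[label=(\roman*), font=\normalfont]
\item If $\alpha \in H$, then $m\alpha=\cyc(L)$ for a formal brane $L$ over $B$.
\item If $\alpha \in \pi_0\Gamma_c(B \times (0,1);\cH)$, then $m\alpha=\cyc(L)$ for a formal brane $L$ supported in $B \times (0,1)$.
\item If $\cyc(L_0)=\cyc(L_1)$, then $m[L_1]-m[L_0]=[\widetilde{L}]-[L]$ in $\Gform(X)$, for a formal brane $L$ and a cover $\widetilde{L}$ of $L$.
\end{enumerate}
\end{corollary}

\section{Proof of the h-principle}
\label{sec:h}

\subsection{Deformations of the leading term}

The ideal $\cJ$ is defined by open conditions. As a result, every deformation of the leading term lifts for a short time. For an object $G$ over $N \times \R$, we write $G_s$ for its restriction to $N \times \{s\}$.

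\begin{lemma}
\label{lem:deform}
Let $A \subset Z \subset N$ be compact and let $F \in \cC(Z)$. Let $G$ be an object of $\cG$ near $Z \times \{0\}$ in $N \times \R$, with an isomorphism $G_0 \iso \gr F$. Suppose that, near $A \times \{0\}$, this is extended to an isomorphism of $G$ with the pullback of $\gr F$. Then for small $s$ there is $F_s \in \cC(Z)$ with
\[
\gr F_s \iso G_s, \qquad \mir F_s \iso \mir F, \qquad F_s|_A \iso F|_A.
\]
The last isomorphism is compatible with the identifications of leading terms.
\end{lemma}
\begin{proof}
Let $\cC'$ and $\cG'$ be the sheaves on $N$ of germs along $N \times \{0\}$ of objects over $N \times \R$. We claim that
\begin{equation}
\label{eq:milnor}
\cC' \longrightarrow \cC \times_{\cG} \cG'
\end{equation}
is an equivalence. We check this on the stalk at $x$.

Restriction maps $\cJ_{(x,0)}(f,g)$ bijectively onto $\cJ_x(f_0,g_0)$, since both are defined by the same strict inequalities at one point. So the square formed by the four spaces of morphisms between generators is cartesian, and its two reduction maps are surjective. It is thus homotopy cartesian. This shows that \eqref{eq:milnor} is fully faithful.

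For essential surjectivity, let $F$ and $G$ be complexes with a homotopy equivalence $\gr F \simeq G_0$. Over a Krull--Schmidt category, a bounded complex is the sum of a minimal complex and of cones of identity maps. Also, a homotopy equivalence between minimal complexes is an isomorphism. Take $F$ minimal. Then $\gr F$ is minimal, since $\cJ_x$ lies in the radical. After adding cones of identity maps to $F$, we may therefore assume that the equivalence is an isomorphism of complexes.

This isomorphism lifts in each degree to an isomorphism over $\cA_x$. So we may assume that $F$ has the same terms as $G_0$, and that $\gr F=G_0$. The differentials of $F$ and $G$ now define a differential over $\cA_{(x,0)}$, by the cartesian square. This proves the claim.

By the claim, the pair $(F,G)$ defines an object of $\cC$ near $Z \times \{0\}$. Let $F_s$ be its slices. Their mirrors are isomorphic for small $s$, as in the proof of Lemma \ref{lem:theta}. Over $A$, this object and the pullback of $F$ have isomorphic images under \eqref{eq:milnor}. This gives the last isomorphism.
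\end{proof}

\begin{remark}
\label{rmk:sheaf}
Send $P(f)$ to the $\Aff$-equivariant sheaf $\bigoplus_a k_{\{t \geq a-f\}}$ on $N \times \R_t$. A convergent series acts by a locally finite sum of restriction maps, so this defines a functor on $\cC$. Let $F$ be a Morse complex on $L$. As in the proof above, near $x$ we can represent $F$ by a complex whose reduction is the standard complex $\gr L$. If a fold has $u(x)=0$, composition with its differential is bijective on morphisms in $\cJ_x$, so the fold splits off by Gaussian elimination. The sheaf of $F$ is thus locally an iterated extension of the standard sheaves of the sheets and cusps. It is therefore microsupported on the cone over $L$, and is a sheaf quantization of the kind considered in \cite{Tamarkin, IK}. We do not use this below.\EndRemark
\end{remark}

\subsection{From lenses to saucers}

\begin{proposition}
\label{prop:relative}
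Let $A \subset Z \subset N$ be compact, with $Z \setminus A$ open in $N$. Let $L$ be a formal brane near $Z$, and let $F \in \cC(Z)$. Suppose that $b: \gr L \to \gr F$ is invertible over $A$, and that $\cyc(\cone b)=0$ in $\pi_0\Gamma_c(Z \setminus A;\cH)$.

Then the union of $L$ with finitely many saucers in $Z \setminus A$ has a Morse complex over $Z$ which has mirror $\mir F$ and agrees with $(F,b)$ near $A$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:lenses}(ii), the map $b$ factors as
\[
\gr L = G^0 \to G^1 \to \dots \to G^r = \gr F,
\]
where $G^i$ is the cone of a map $\delta_i: W_i[-1] \to G^{i-1}$, and $W_i$ is a shift of a lens in $Z \setminus A$.

We first split these extensions. Over $N \times \R$, consider the cone of the composite
\[
W_r(|s|)[-1] \xrightarrow{\ \tau_{|s|}\ } W_r[-1] \xrightarrow{\ \delta_r\ } G^{r-1}.
\]
This family is constant near $A$ and equals $G^r$ at $s=0$. For $s \neq 0$ it equals $G^{r-1} \oplus W_r(|s|)$, because $\tau_{|s|}$ then vanishes in $\cG$. By Lemma \ref{lem:deform}, we may replace $F$ by an object with this leading term, without changing its mirror or its germ along $A$. Repeat this with $\delta_{r-1}, \dots, \delta_1$, keeping the summands already split off constant. The leading term becomes the direct sum of $\gr L$ and of shifts of lenses.

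It remains to deform each lens $W(p+q,p-q)$ into a saucer. Here $q \geq 0$ is supported in the interior of a ball $D \subset Z \setminus A$. Choose a smooth function $u$ with $D=\{u \geq 0\}$, having $0$ as a regular value. By mollifying, choose continuous families $p_s$ and $q_s \geq 0$ which equal $p$ and $q$ at $s=0$ and are smooth for $s \neq 0$. We keep the support of $q_s$ in the interior of $D$. Put
\[
r_s = q_s + |s|\,u_+^{3/2}.
\]
For $s \neq 0$ we have $r_s=(u_s)_+^{3/2}$, where $u_s$ is smooth, is positive in the interior of $D$, and equals $|s|^{2/3}u$ off the support of $q_s$. Hence $W(p_s+r_s,p_s-r_s)$ is the leading term of the saucer $(p_s,u_s,k,0)$. At $s=0$ it is the given lens. A last application of Lemma \ref{lem:deform} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:h}]
Saucers have $\cyc=0$. So (i) implies (ii), by the definition of $\trop$.

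Conversely, assume (ii). By Proposition \ref{prop:lift}, choose $F \in \cC(B)$ with mirror $V$. The cone of the zero map $\gr L \to \gr F$ has class $\trop(V)-\cyc(L)=0$. Apply Proposition \ref{prop:relative} with $Z=B$ and $A=\emptyset$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:main}

In this section, $m$ denotes a positive integer which may change from one use to the next, and which is always $1$ if $B$ is a torus. We put $R=\Z$ if $B$ is a torus, and $R=\Q$ otherwise.

\subsection{Construction of cobordisms}

\begin{proposition}
\label{prop:cobordism}
Let $(L_0,F_0)$ and $(L_1,F_1)$ be unobstructed branes over $B$. Suppose that $L_0$ and $L_1$ are formally cobordant and that $\mir F_0 \iso \mir F_1$. Then the $m$-fold sums of the two branes are joined by an unobstructed cobordism with one end on each side.
\end{proposition}
\begin{proof}
Put $Z=B \times [0,1]$ and $A=B \times \{0,1\}$. Let $L$ be a formal cobordism which is constant outside a compact subset of $B \times (0,1)$. Apply Proposition \ref{prop:lift} to the pullback of $\mir F_0$. This gives $F \in \cC(Z)$ which is the pullback of $F_i$ near $B \times \{i\}$.

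We have an isomorphism $\gr L \iso \gr F$ over $A$. By Lemma \ref{lem:localization}(i), it extends to a map $b: \gr L(h) \to \gr F$ over $Z$, for a smooth function $h$ vanishing near $A$. Let
\[
\alpha = \cyc(\cone b) \in \pi_0\Gamma_c(B \times (0,1);\cH).
\]
By Corollary \ref{cor:formal}(ii), $m\alpha=\cyc(L')$ for a formal brane $L'$ supported in $B \times (0,1)$. The cone of
\[
(b^{\oplus m},0): \gr L(h)^{\oplus m} \oplus \gr L' \longrightarrow \gr F^{\oplus m}
\]
has class $m\alpha-\cyc(L')=0$. Proposition \ref{prop:relative} now gives an unobstructed brane over $Z$ with the required germs along $A$. Extend it by cylinders to $B \times \R$.
\end{proof}

\begin{lemma}
\label{lem:triangle}
Let $(L',F')$ and $(L'',F'')$ be unobstructed branes, and let $\mir F' \to V \to \mir F''$ be an exact triangle. Then $L' \sqcup L''$ has a Morse complex $F$ with mirror $V$ such that
\[
[L' \sqcup L'',F] = [L',F']+[L'',F''] \quad \text{in } \Gunob(X).
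\]
For the split triangle, one can take $F=F' \oplus F''$.
\end{lemma}
\begin{proof}
By \eqref{eq:invert}, the connecting map lifts to a map $\delta: F''(c)[-1] \to F'$. After precomposing with $\tau_1$, we may assume that $\gr\delta=0$. Note that $L''(c)=L''$ and $F''(c) \iso F''$, because $c \in \Aff$. So $F=\cone\delta$ is a Morse complex on $L' \sqcup L''$ with mirror $V$.

Choose a smooth function $h(s) \geq 0$ which equals $0$ for $s \ll 0$ and equals $s$ for $s \gg 0$. The cone of $\delta\circ\tau_h$ is a Morse complex on $L' \sqcup L''(h)$ over $B \times \R$. It is a cobordism with negative end $F$ and positive ends $F'$ and $F''$.
\end{proof}

\subsection{End of the proof}

\begin{lemma}
\label{lem:same}
Unobstructed branes with isomorphic mirrors have the same class in $\Gunob(X) \otimes R$.
\end{lemma}
\begin{proof}
Let the branes be $(L_0,F_0)$ and $(L_1,F_1)$. Since $\cyc(L_i)=\trop(\mir F_i)$, Corollary \ref{cor:formal}(iii) applies. By Lemma \ref{lem:triangle}, we may pass to $m$-fold sums. So we may assume that
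\[
[L_1]-[L_0]=[\widetilde{L}]-[L] \quad \text{in } \Gform(X),
\]
where $\widetilde{L}$ is a cover of $L$.

Choose a formal brane $L'$ with $[L']=-[L]$. By Theorem \ref{thm:h}, after adding saucers to $L'$, the union $L \sqcup L'$ has a Morse complex $C$ with zero mirror. The saucers do not change the class $[L']$. The relation for covers and Proposition \ref{prop:cobordism} give
\[
[\widetilde{L} \sqcup L',C] = [L \sqcup L',C] = 0 \quad \text{in } \Gunob(X) \otimes R.
\]
On the other hand, $L_0 \sqcup \widetilde{L} \sqcup L'$ is formally cobordant to $L_1$, and $F_0 \oplus C$ has the same mirror as $F_1$. Using Proposition \ref{prop:cobordism} again, we get
\[
[L_1,F_1] = [L_0,F_0] + [\widetilde{L} \sqcup L',C] = [L_0,F_0]. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $V$ be a perfect complex on $Y$. By Corollary \ref{cor:formal}(i) and Theorem \ref{thm:h}, there is an unobstructed brane $(L,F)$ with mirror $V^{\oplus m}$. For a torus, this proves the second assertion of (i). Put
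\[
\Psi(V) = \tfrac{1}{m}[L,F] \in \Gunob(X) \otimes R.
\]
By Lemma \ref{lem:same}, this is independent of the choices. By Lemma \ref{lem:triangle}, applied to a multiple of a given exact triangle, $\Psi$ is additive. So it defines a homomorphism $K_0(Y) \otimes R \to \Gunob(X) \otimes R$. On generators we have $\Theta\Psi(V)=[V]$ and $\Psi\Theta[L,F]=[L,F]$. Hence $\Psi$ is inverse to $\Theta \otimes R$.
\end{proof}

\section{Computations}
\label{sec:computations}

\subsection{Fibers and zero-cycles}

\begin{proof}[Proof of Theorem \ref{thm:fibers}]
Write $B=U/\Gamma$ for a real vector space $U$, and let $M \subset U^*$ be the lattice of integral slopes. Then
\[
X = U/\Gamma \times U^*/M, \qquad Y = \Hom(M,\Lambda^*)/\Gamma,
\]
where $\gamma \in \Gamma$ acts through the character $T^{\langle \gamma,\cdot\rangle}$. The second fibration has base $B'=U^*/M$, with lattice of integral slopes $\Gamma$. The map $(v,p) \mapsto (p,-v)$ identifies $X$ symplectically with $T^*B'/\Gamma$. The corresponding mirror is $Y'=\Hom(\Gamma,\Lambda^*)/M$.

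The variety $Y'$ is dual to $Y$. The point $y \in Y$ represented by a character $\chi$ corresponds to the line bundle $\mathcal{P}_y$ on $Y'$ with constant factor of automorphy $\chi$ \cite{BL}.

Write $\chi=T^{\langle v,\cdot\rangle}\rho$, where $\rho$ is unitary. The fiber over $v$ is the section over $B'$ with local primitive $f=-\langle v,\cdot\rangle$. The Morse complex of $F_y$ is $P(f)$, glued along the deck transformation $\mu \in M$ by the canonical isomorphism $T^{\langle v,\mu\rangle}$ multiplied by the holonomy $\rho(\mu)$. Its mirror is $\mathcal{P}_y$.

We now apply Theorem \ref{thm:main} to $B'$, followed by GAGA and the Fourier--Mukai equivalence \cite{Mukai}. This gives
\[
\sum n_i[F_{y_i}]=0 \iff \sum n_i[\mathcal{P}_{y_i}]=0 \text{ in } K_0(Y') \iff \sum n_i[\cO_{y_i}]=0 \text{ in } K_0(Y).
\]
It remains to recall why the natural map $\CH_0(Y) \to K_0(Y)$ is injective. A cycle $\sum n_iy_i$ in its kernel is torsion by Riemann--Roch. Taking the determinant of $\sum n_i[\mathcal{P}_{y_i}]$ shows that its Albanese image is zero. The field $\Lambda$ is algebraically closed of characteristic zero, so the Albanese map is injective on torsion by Roitman's theorem \cite{Roitman}. Hence the cycle is rationally equivalent to zero.
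\end{proof}

\subsection{Branes of rank one}

\begin{proof}[Proof of Proposition \ref{prop:rank_one}]
By Proposition \ref{prop:formal}, the formal cobordism group for rank one local systems is $\pi_0(\bE \wedge \mathrm{B}k^*_+)$. After tensoring with $\Q$, the map $\cyc$ is the direct sum over $j$ of the maps
\[
\pi_{-j}\bE \otimes \textstyle\bigwedge^j (k^* \otimes \Q) \longrightarrow \pi_{-j}\bE \otimes K_j(k) \otimes \Q.
\]
These are given by products of units, since $\Sus\mathrm{B}k^* \to \bK$ is a ring map. As $B$ is orientable, $\pi_{-n}\bE=H^n(B;\Z)=\Z$.

Let $p_3,\dots,p_n$ be distinct primes greater than $3$. The element
\[
3 \wedge (1-3) \wedge p_3 \wedge \dots \wedge p_n
\]
is non-zero in $\bigwedge^n(k^* \otimes \Q)$. It maps to zero by the Steinberg relation. Hence there is a formal brane $L$ of rank one which has infinite order and satisfies $\cyc(L)=0$.

By Theorem \ref{thm:h}, the union of $L$ with some saucers has a Morse complex with zero mirror. Saucers have rank one and are formally null-cobordant. Finally, every unobstructed cobordism of rank one gives a formal cobordism of rank one between the unions of its ends, by deforming the heights $c_j$ to zero. So this brane has infinite order modulo such cobordisms.
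\end{proof}

\begin{thebibliography}{HKKP26}

\bibitem[Abo14]{Abouzaid}
M.~Abouzaid. Family Floer cohomology and mirror symmetry. In \emph{Proceedings of the ICM, Seoul}, 2014. arXiv:1404.2659.

\bibitem[AG18]{AG}
D.~\'Alvarez-Gavela. The simplification of singularities of Lagrangian and Legendrian fronts. \emph{Invent. Math.}, 214, 2018.

\bibitem[AJ10]{AJ}
M.~Akaho and D.~Joyce. Immersed Lagrangian Floer theory. \emph{J. Differential Geom.}, 86, 2010.

\bibitem[Arn80]{Arnold}
V.~I. Arnol'd. Lagrange and Legendre cobordisms. I. \emph{Funktsional. Anal. i Prilozhen.}, 14(3), 1980.

\bibitem[BBP24]{BBP}
D.~Berwick-Evans, P.~Boavida de Brito, and D.~Pavlov. Classifying spaces of infinity-sheaves. \emph{Algebr. Geom. Topol.}, 24, 2024.

\bibitem[BC14]{BC}
P.~Biran and O.~Cornea. Lagrangian cobordism and Fukaya categories. \emph{Geom. Funct. Anal.}, 24, 2014.

\bibitem[BGT13]{BGT}
A.~Blumberg, D.~Gepner, and G.~Tabuada. A universal characterization of higher algebraic $K$-theory. \emph{Geom. Topol.}, 17, 2013.

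\bibitem[BL91]{BL}
S.~Bosch and W.~L\"utkebohmert. Degenerating abelian varieties. \emph{Topology}, 30, 1991.

\bibitem[Bos21]{Bosshard}
V.~Bosshard. Lagrangian cobordisms in Liouville manifolds. Preprint, 2021.

\bibitem[Efi24]{Efimov}
A.~I. Efimov. $K$-theory and localizing invariants of large categories. arXiv:2405.12169, 2024.

\bibitem[EG98]{EG}
Y.~Eliashberg and M.~Gromov. Lagrangian intersection theory: finite-dimensional approach. \emph{Amer. Math. Soc. Transl. Ser. 2}, 186, 1998.

\bibitem[Eli84]{Eliashberg}
Y.~Eliashberg. Cobordisme des solutions de relations diff\'erentielles. In \emph{South Rhone seminar on geometry, I}. Hermann, Paris, 1984.

\bibitem[Fuk05]{Fukaya}
K.~Fukaya. Multivalued Morse theory, asymptotic analysis and mirror symmetry. \emph{Proc. Sympos. Pure Math.}, 73, 2005.

\bibitem[GR03]{GR}
O.~Gabber and L.~Ramero. \emph{Almost ring theory}. Lecture Notes in Math. 1800, Springer, 2003.

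\bibitem[Gui23]{Guillermou}
S.~Guillermou. Sheaves and symplectic geometry of cotangent bundles. \emph{Ast\'erisque}, 440, 2023.

\bibitem[Hau15]{Haug}
L.~Haug. The Lagrangian cobordism group of $T^2$. \emph{Selecta Math.}, 21, 2015.

\bibitem[HKKP26]{HKKP}
F.~Haiden, L.~Katzarkov, M.~Kontsevich, and P.~Pandit. Towards categorical K\"ahler geometry. arXiv:2609.00978, 2026.

\bibitem[HR15]{HR}
M.~B. Henry and D.~Rutherford. Equivalence classes of augmentations and Morse complex sequences of Legendrian knots. \emph{Algebr. Geom. Topol.}, 15, 2015.

\bibitem[Igu02]{Igusa}
K.~Igusa. \emph{Higher Franz--Reidemeister torsion}. AMS/IP Stud. Adv. Math. 31, 2002.

\bibitem[IK23]{IK}
Y.~Ike and T.~Kuwagaki. Microlocal categories over Novikov rings. arXiv:2307.01561, 2023.

\bibitem[KS01]{KS}
M.~Kontsevich and Y.~Soibelman. Homological mirror symmetry and torus fibrations. In \emph{Symplectic geometry and mirror symmetry}. World Scientific, 2001.

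\bibitem[Lur09]{HTT}
J.~Lurie. \emph{Higher topos theory}. Princeton University Press, 2009.

\bibitem[MB24]{MB}
\'A.~Mu\~niz-Brea. Lagrangian cobordisms and $K$-theory of symplectic bielliptic surfaces. Preprint, 2024.

\bibitem[Muk81]{Mukai}
S.~Mukai. Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves. \emph{Nagoya Math. J.}, 81, 1981.

\bibitem[Qui73]{Quillen}
D.~Quillen. Higher algebraic $K$-theory. I. In Lecture Notes in Math. 341, Springer, 1973.

\bibitem[RF23]{RF23}
D.~Rathel-Fournier. Unobstructed Lagrangian cobordism groups of surfaces. arXiv:2307.03124, 2023.

\bibitem[RF24]{RF24}
D.~Rathel-Fournier. On cobordism groups of Lagrangian immersions. arXiv:2409.14651, 2024.

\bibitem[Roi80]{Roitman}
A.~A. Roitman. The torsion of the group of $0$-cycles modulo rational equivalence. \emph{Ann. of Math.}, 111, 1980.

\bibitem[RS18]{RS}
D.~Rutherford and M.~G. Sullivan. Generating families and augmentations for Legendrian surfaces. \emph{Algebr. Geom. Topol.}, 18, 2018.

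\bibitem[SS21]{SS}
N.~Sheridan and I.~Smith. Lagrangian cobordism and tropical curves. \emph{J. Reine Angew. Math.}, 774, 2021.

\bibitem[Sus95]{Suslin}
A.~A. Suslin. Excision in integer algebraic $K$-theory. \emph{Proc. Steklov Inst. Math.}, 208, 1995.

\bibitem[Tam18]{Tamarkin}
D.~Tamarkin. Microlocal condition for non-displaceability. In \emph{Algebraic and analytic microlocal analysis}. Springer, 2018.

\bibitem[Tamm18]{Tamme}
G.~Tamme. Excision in algebraic $K$-theory revisited. \emph{Compos. Math.}, 154, 2018.

\bibitem[Tho97]{Thomason}
R.~W. Thomason. The classification of triangulated subcategories. \emph{Compositio Math.}, 105, 1997.

\bibitem[TT90]{TT}
R.~W. Thomason and T.~Trobaugh. Higher algebraic $K$-theory of schemes and of derived categories. In \emph{The Grothendieck Festschrift, III}. Birkh\"auser, 1990.

\end{thebibliography}

\end{document}
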